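\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\Tr}{Tr}

\title{On dilatations in Veech groups:\\
Teichm\"uller curves and a Lehmer gap for graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the pseudo-Anosov elements in the Veech groups of algebraically
primitive Teichm\"uller curves have dilatations bounded away from $1$,
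uniformly over all genera and strata. This answers a question of Leininger for
these curves. Such a bound holds for every Veech group, lattice or not, that
contains a parabolic and whose trace field has degree within a fixed distance
of the maximum. The proof rests on a gap theorem for Jacobians of graphs: the
norm of an integral self-adjoint operator on the cycle space of a metric graph
is at most $2$ or greater than $2+\epsilon$, for an absolute $\epsilon>0$.
\end{abstract}

\section{Introduction}\label{intro}

Let $S$ be a closed oriented surface of genus $g$, possibly with marked
points, and let $q$ be a quadratic differential on $S$. We write
$\Stab(q)<\Mod(S)$ for the stabilizer of the Teichm\"uller disk of $q$. This
group acts by affine maps of the flat structure, and the derivatives form a
Fuchsian group, the \emph{Veech group}. If the Veech group is a lattice, the
disk covers a \emph{Teichm\"uller curve}, on which each pseudo-Anosov
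$\phi\in\Stab(q)$ traces a closed geodesic of length $\log\lambda(\phi)$. Here
$\lambda(\phi)$ is the dilatation.

The least dilatation in genus $g$ tends to $1$ as $g$ grows (Penner
\cite{Pe}). Leininger \cite[Theorem 6.2]{Le} proved that this does not happen
in groups generated by two positive multi-twists, where every dilatation is at
least Lehmer's number $\lambda_L\approx1.17628$. He then asked whether the
dilatations in lattice Veech groups are bounded away from $1$
\cite[Question 9.6]{Le}. His method needs explicit generators, and these are
not available for a general Veech group. Our argument uses only one
multi-twist, together with the way the trace field acts on the dual graph of
its curves.

\subsection{Teichm\"uller curves}

Suppose $\Stab(q)$ contains a pseudo-Anosov with dilatation $\lambda$. The
\emph{trace field} $\Q(\lambda+\lambda^{-1})$ depends only on $q$ (Kenyon and
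Smillie \cite{KS}), and we denote its degree by $d(q)$. Set $r(q)=g$ if $q$ is
the square of a $1$--form. Otherwise let $r(q)$ be the genus of the
orientation double cover, minus $g$. Then $d(q)\le r(q)$.

\medskip\noindent{\bf Theorem \ref{main1}}\quad
{\sl For each $k\ge0$ there is $\lambda_k>1$ with the following property. If
$\Stab(q)$ contains a non-trivial positive multi-twist and $d(q)\ge r(q)-k$,
then $\lambda(\phi)\ge\lambda_k$ for every pseudo-Anosov $\phi\in\Stab(q)$.}
\medskip

The constant does not depend on $S$. A Teichm\"uller curve always has a cusp
(Veech \cite{Ve}), so its stabilizer contains a multi-twist. The curve is
\emph{algebraically primitive} if $q$ is a square and $d(q)=g$.

\medskip\noindent{\bf Corollary \ref{primitive}}\quad
{\sl Every closed geodesic on an algebraically primitive Teichm\"uller curve,
in any genus and any stratum, has length at least $\log\lambda_0$.}
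\medskip

There are finitely many such curves in each genus $g\ge3$ (Eskin, Filip and
Wright \cite{EFW}), but this gives no bound uniform in $g$. In hyperelliptic
components all dilatations exceed $\sqrt2$ (Boissy and Lanneau \cite{BL}), and
the algebraically primitive curves of large genus have been classified by Lee
\cite{Lee1,Lee2}. We use no classification.

For an arbitrary Teichm\"uller curve, the trace field acts by real
multiplication on a factor of the Jacobian (M\"oller \cite{Mo}). Let $e(q)$ be
the exponent of the polarization induced on that factor. A topological
definition, which does not require a lattice, is given in Section
\ref{rmsection}.

\medskip\noindent{\bf Theorem \ref{main2}}\quad
{\sl If $\Stab(q)$ contains a non-trivial positive multi-twist, then its
dilatations are bounded below by a number greater than $1$ that depends only
on $e(q)$.}

\subsection{Thurston's construction}

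Let $A=a_1\cup\dots\cup a_n$ and $B=b_1\cup\dots\cup b_m$ be essential
$1$--manifolds that together fill $S$, and let $\mathcal N$ be the matrix of
intersection numbers $i(a_i,b_j)$. Thurston \cite{Th} constructs a quadratic
differential $q_{A,B}$ whose stabilizer contains the positive multi-twists
$T_A$ and $T_B$. Leininger's theorem concerns the subgroup
$\langle T_A,T_B\rangle$. The rest of the stabilizer is usually unknown, but we
can bound its dilatations.

\medskip\noindent{\bf Theorem \ref{main3}}\quad
{\sl If the characteristic polynomial of $\mathcal N\mathcal N^{t}$ is
irreducible, then $\lambda(\phi)\ge\lambda_0$ for every pseudo-Anosov
$\phi\in\Stab(q_{A,B})$.}

\subsection{A gap for graphs}

Let $G$ be a finite connected graph with edge lengths $m_e>0$. Its cycle space
$Z(G)=H_1(G;\R)$ has the inner product $\langle x,y\rangle=\sum m_ex_ey_e$. An
operator on $Z(G)$ is \emph{integral} if it preserves $H_1(G;\Z)$. The
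theorems above all come from the following one.

\medskip\noindent{\bf Theorem \ref{gap}}\quad
{\sl For each $N\ge1$ there is $\epsilon(N)\in(0,1)$ with the following
property. Let $t$ and $u$ be commuting self-adjoint operators on $Z(G)$ such
that $uf(t)$ is integral for every $f\in\Z[x]$. If $\|u\|\le N$ and
$\|t\|\le2+\epsilon(N)$, then $u$ annihilates every eigenvector of $t$ whose
eigenvalue lies outside $[-2,2]$.}
\medskip

Taking $u=1$, no integral self-adjoint operator has norm in
$(2,2+\epsilon(1)]$. When $G$ is a bouquet of unit circles, these operators
are the integer symmetric matrices. In that case a gap was found by
Dobrowolski \cite{Do} for the Mahler measure, and the sharp gaps for both
Mahler measure and norm by McKee and Smyth \cite{MS}. The case of adjacency
matrices is the one used in \cite{Le}. The sharp results depend on lists of
forbidden submatrices, and so on an orthogonal basis of the lattice, which
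$H_1(G;\Z)$ lacks in general.

Our proof goes as follows. If $t$ has norm just above $2$, then differences of
Chebyshev polynomials in $t$ give integral operators that stay a bounded
distance from a very long line segment. Applied to a suitable circuit, they
produce a cycle with large coefficients supported on a subgraph of bounded
length. Bounded integral operators then move this cycle through many nearly
proportional values. However, the flux of these images between the cells of a
random partition of $G$ can take only boundedly many values.

\medskip\noindent{\bf Remarks}

(1)\quad We do not settle Leininger's question for all Teichm\"uller curves;
Section \ref{applications} describes what remains. Our constants are
effective, but extremely close to $1$.

(2)\quad The self-adjointness of real multiplication on a dual graph is well
known. It is a case of Grothendieck's monodromy pairing, and is central to the
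work of Bainbridge and M\"oller \cite{BM}; compare also Hubert and Lanneau
\cite{HL}. Partitions by balls of random radius are a standard tool in metric
geometry (see eg \cite{CKR}). The last step of our proof was suggested by the
closure theorem of Federer and Fleming \cite{FF}, although that theorem is not
used.

\medskip
Section \ref{surfaces} recalls the facts we need about affine automorphisms
and passes from the surface to a graph. Section \ref{graphs} develops the
estimates for cycles in graphs, and Section \ref{gapsection} proves Theorem
\ref{gap}. The dilatation bounds are deduced in Section \ref{bounds}, and
Section \ref{applications} contains some consequences and questions. The
appendix gives the explicit constant $\sqrt{\lambda_L}$ in a special case.

\section{Affine automorphisms and homology}\label{surfaces}

For background on this section see Thurston \cite{Th}, Veech \cite{Ve} and
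McMullen \cite{Mc}.

\subsection{Passing to a $1$--form}\label{cover}

If $q=\omega^2$, let $X=S$ and let $\iota=-1$, as an operator on
$H=H_1(X;\R)$. Otherwise let $X\to S$ be the orientation double cover, on
which $q$ becomes a square $\omega^2$, and let $\iota$ be the action of the
deck involution on $H=H_1(X;\R)$. In both cases $H^-=\ker(1+\iota)$ is a
rational symplectic subspace of dimension $2r(q)$. Each element of $\Stab(q)$
lifts to an affine automorphism of $(X,\omega)$ whose action on $H$ commutes
with $\iota$.

If $\Stab(q)$ contains a non-trivial positive multi-twist, a lift of it has
parabolic derivative. By \cite{Ve}, a power of the lift has the form
\begin{equation}\label{twist}
T=\prod_e T_{a_e}^{m_e},\qquad m_e\in\Z_{>0},
\end{equation}
where the $a_e$ are the cores of a decomposition of $X$ into cylinders.

\subsection{Real multiplication}\label{rmsection}

We write $x\cdot y$ for the intersection form, and call an operator $F$ on $H$
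\emph{self-adjoint} if $Fx\cdot y=x\cdot Fy$. Let $V\subset H^-$ be the plane
Poincar\'e dual to the span of $\mathrm{Re}\,\omega$ and
$\mathrm{Im}\,\omega$. An affine automorphism preserves $V$, and acts on it by
a conjugate of its derivative.

Fix an affine pseudo-Anosov $\phi$ of $X$ with dilatation $\lambda$. The
following is \cite[Theorem 5.3]{Mc}.

\begin{theorem}[McMullen]\label{simple}
Exactly one root of the characteristic polynomial of $\phi_*$ on $H$, counted
with multiplicity, has modulus $\lambda$. All the others have smaller modulus.
\end{theorem}

Set $\tau=\phi_*+\phi_*^{-1}$ and $\theta=\Tr(D\phi)=\pm(\lambda+\lambda^{-1})$.
The operator $\tau$ is integral and self-adjoint. The spectrum of $\phi_*$ is
invariant under inversion, so every eigenvalue of $\tau$ has modulus at most
$|\theta|$, and the generalized $\theta$--eigenspace of $\tau$ is $V$. Let $P$
be the minimal polynomial of $\theta$, of degree $d=d(q)$, and let
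$U=\ker P(\tau)$.

\begin{lemma}\label{rm}
The space $U$ is the smallest rational subspace containing $V$. It has
dimension $2d$, and $H=U\oplus U^\perp$. Every affine automorphism preserves
this splitting and commutes with $\tau$ on $U$.
\end{lemma}

\begin{proof}
By Galois conjugation, the generalized eigenspace of $\tau$ for a conjugate
$\theta^\sigma$ is the plane $V^\sigma\subset H\otimes\C$, and $\tau$ is
scalar on it. Hence $U\otimes\C=\bigoplus V^\sigma$. Generalized eigenspaces
of a self-adjoint operator are orthogonal, so $U^\perp\otimes\C$ is the sum of
the remaining ones. An affine automorphism is integral and preserves $V$, so
it preserves each $V^\sigma$.
\end{proof}

In particular $U\subset H^-$, and $U$ does not depend on $\phi$. Let $\Pi$ be
the projection onto $U$ along $U^\perp$. We define $e(q)$ to be the least
positive integer for which $e(q)\Pi$ is integral. By the lemma, $f(\tau)\Pi$
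is self-adjoint and commutes with all affine automorphisms, for every
polynomial $f$.

\subsection{The dual graph}

Let $T$ be an affine multi-twist as in (\ref{twist}). Its \emph{dual graph}
$G$ has a vertex for each component of $X\setminus\bigcup a_e$, and an edge of
length $m_e$ for each $a_e$. The collapse $X\to G$ induces a surjection
\[
\kappa\colon H_1(X;\Z)\to H_1(G;\Z),\qquad \kappa(x)_e=a_e\cdot x .
\]
Since $T_*x=x+\sum m_e(a_e\cdot x)a_e$, we have
\begin{equation}\label{pairing}
(T_*x-x)\cdot y=\langle\kappa x,\kappa y\rangle .
\end{equation}
Moreover $\kappa(V)\ne0$, because $T_*$ is not the identity on $V$.

\begin{lemma}\label{descend}
If $F$ is self-adjoint on $H$ and commutes with $T_*$, then there is a unique
operator $F_G$ on $Z(G)$ with $F_G\kappa=\kappa F$, and $F_G$ is self-adjoint.
Its eigenvalues are eigenvalues of $F$, and it is integral if $F$ is.
\end{lemma}

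\begin{proof}
By (\ref{pairing}),
$\langle\kappa Fx,\kappa y\rangle=\langle\kappa x,\kappa Fy\rangle$. So $F$
preserves $\ker\kappa$ and induces a self-adjoint operator on the quotient.
The rest follows from the surjectivity of $\kappa$.
\end{proof}

\section{Cycles in metric graphs}\label{graphs}

In this section and the next, $G$ is any finite connected metric graph, with
loops and multiple edges allowed. We orient the edges arbitrarily.

\subsection{Mass and size}

For a real $1$--chain $z$, define its norm, \emph{mass} and \emph{size} by
\[
\|z\|^2=\sum_e m_ez_e^2,\qquad M(z)=\sum_e m_e|z_e|,\qquad
\size(z)=\sum_{z_e\neq0}m_e .
\]
These are unchanged by subdivision of edges, and they satisfy
\begin{equation}\label{mass}
M(z)\le\size(z)^{1/2}\|z\|\ \text{ for all } z,\qquad
M(z)\le\|z\|^2\ \text{ for integral } z.
\end{equation}
A \emph{circuit} is an oriented embedded circle $c$. Its length is
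$M(c)=\|c\|^2$. Every cycle has a \emph{circuit decomposition}
$z=\sum\xi_ic_i$ with $\xi_i>0$ and no cancellation on any edge, obtained by
following the direction of $z$ until a circuit closes up and then subtracting.
If $z$ is integral, the $\xi_i$ can be taken to be integers.

The next lemma says that a segment near the integral chains has small support,
however long the segment is.

\begin{lemma}\label{sizelemma}
Let $w$ be a chain and $R>0$. Suppose that for each $s\in[0,R]$ there is an
integral chain $z_s$ with $\|z_s-sw\|\le\beta$. Then
$\size(z_R)\le28\beta^2$.
\end{lemma}

\begin{proof}
For each $s$ we have $\sum m_e\,\mathrm{dist}(sw_e,\Z)^2\le\beta^2$. If
$R|w_e|\ge\frac12$, the average of $\mathrm{dist}(sw_e,\Z)^2$ over $[0,R]$ is
at least $\frac1{24}$. So these edges have total length at most $24\beta^2$.
On any other edge in the support of $z_R$, the chain $z_R-Rw$ has a
coefficient of modulus at least $\frac12$. Those edges have total length at
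most $4\beta^2$.
\end{proof}

\subsection{Short circuits}

We use the following form of the girth bound of Bollob\'as, Szemer\'edi and
Thomason (see \cite{BS}).

\begin{lemma}\label{short}
A cycle of size at most $L$ can be written as a finite sum
$\sum_{i\ge1}\xi_ic_i$, where $\xi_i\in\R$ and $c_i$ is a circuit with
$M(c_i)\le4L\log_2(4i)/i$.
\end{lemma}

\begin{proof}
We first show that a graph of length at most $L$ and first Betti number
$i\ge1$ has a circuit of length at most $4L\log_2(4i)/i$. For as long as
possible, delete vertices of valence at most one, merge two distinct edges at
a vertex of valence two, or delete an edge longer than $2L/i$. The last
operation occurs fewer than $i/2$ times, so some component survives. It is
either a single loop, or has fewer than $2i$ vertices, all of valence at least
three. In the latter case a ball of radius $k$ in which no two paths from the
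center meet has at least $2^k$ vertices. In either case there is a circuit
with at most $2\log_2(2i)+2$ edges, each of length at most $2L/i$.

Now apply this to the support of the cycle, with Betti number $i$, to find
$c_i$. Subtract a multiple of $c_i$ so as to clear one of its edges, and
delete that edge. The Betti number drops by one, and we repeat.
\end{proof}

What matters below is that these bounds on the lengths are square summable.

\subsection{Random partitions}

Given $p\ge1$, we call a linear functional $\alpha$ on $Z(G)$
\emph{$p$--small} if $|\alpha(c)|\le M(c)^p$ for every circuit $c$. By circuit
decomposition, the same inequality then holds for every integral cycle. We
write $|\cdot|$ for the $\ell^1$ norm on $\R^k$.

\begin{proposition}\label{partition}
For each $L\ge1$ there is $C\ge1$ with the following property. Given $G$ and a
non-zero cycle $y$ with $\size(y)\le L$, there is a random linear map
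$\pi\colon Z(G)\to\R^k$, with $k\le C$, which takes integral cycles into
$\Z^k$ and satisfies:
\begin{enumerate}
\item $\mathbb E|\pi z|\le C\,M(z)$ for every cycle $z$;
\item $\mathbb P(\pi z\ne0)\le C\,M(z)^2$ for every integral cycle $z$;
\item with probability at least $\frac34$, for every $p\ge1$ and every
$p$--small $\alpha$,
\[
|\alpha(y)|\le C\,2^{-p}M(y)+C^p|\pi y| .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\delta=\frac1{30}$, and subdivide $G$ so that every edge has length at
most $\delta$.

\smallskip\emph{The centers.}
Let $L_1\ge L_2\ge\cdots$ be the lengths of the components of the support of
$y$, followed by zeros. Since $\sum L_i\le L$ and the harmonic series
diverges, there is an $n$, bounded in terms of $L$, such that
\begin{equation}\label{choice}
n\ge 2L/\delta\qquad\text{and}\qquad nL_n\le\delta^2/(16L).
\end{equation}
Among the vertices of the first $n$ components, choose a maximal set
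$o_1,\dots,o_\nu$ with pairwise distances in $G$ greater than $\delta$. A
component containing $j\ge2$ of these centers has length at least $j\delta/2$,
as one sees from the disjoint balls of radius $\delta/2$. Hence
$\nu\le n+2L/\delta\le2n$.

\smallskip\emph{The partition.}
For a vertex $v$, let $\rho_a(v)=\mathrm{dist}(v,o_a)$ for $1\le a\le\nu$, and
let $\rho_0(v)$ be the least of these. Choose $r_0\in[\delta,2\delta]$ and
$r_1,\dots,r_\nu\in[2\delta,3\delta]$ uniformly and independently. Give $v$
the label $0$ if $\rho_0(v)>r_0$. Otherwise label it by the least $a\ge1$ with
$\rho_a(v)\le r_a$.

For $0\le a<b\le\nu$, let $(\pi z)_{ab}$ be the net flow of $z$ along the
edges from label $a$ to label $b$. Thus $\pi z$ is a cycle in the complete
graph on the labels. Let $\cut(z)$ be the sum of $|z_e|$ over the edges whose
ends have different labels, so that $|\pi z|\le\cut(z)$.

We say that the index $a$ \emph{splits} a connected subgraph if
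$\rho_a\le r_a$ holds at some of its vertices but not at all of them. For a
subgraph of length $\ell$ this has probability at most $\ell/\delta$,
independently for different $a$. An edge whose ends have different labels is
split by some index, so
\begin{equation}\label{cutbound}
\mathbb E\cut(z)\le(\nu+1)M(z)/\delta .
\end{equation}
This proves (1). A connected subgraph split by at most one index carries at
most two labels, so $\pi$ vanishes on the cycles supported in it. Hence
$\mathbb P(\pi c\ne0)\le((\nu+1)M(c)/\delta)^2$ for a circuit $c$, and (2)
follows by circuit decomposition.

\smallskip\emph{Proof of (3).}
The first $n$ components have no vertex labeled $0$. By (\ref{choice}), the
probability that some component is split both by $0$ and by another index is
therefore at most
\[
\sum_{i>n}\nu L_i^2/\delta^2\le2nL_nL/\delta^2\le\tfrac18 .
\]
Together with (\ref{cutbound}), this shows that with probability at least
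$\frac34$ no component is split in this way and
\begin{equation}\label{fewcuts}
\cut(y)\le8(\nu+1)M(y)/\delta .
\end{equation}
Fix such a partition. Write $y=y'+y''$, where $y''$ is the part of $y$ on
those components that contain a vertex labeled $0$. Each of these is either
labeled $0$ throughout or split by $0$ alone, so $\pi y''=0$. Each has length
at most $L_n\le\delta$, so circuit decomposition gives
\begin{equation}\label{dust}
|\alpha(y'')|\le\delta^{p-1}M(y).
\end{equation}

Whenever two distinct non-zero labels $a,b$ occur at the ends of an edge,
choose a path $g_{ab}=-g_{ba}$ from $o_a$ to $o_b$ of length at most
$7\delta$. Set $g_{aa}=0$. For a cycle $z$ that avoids the label $0$, define
the cycle $\bar z=\sum_{a<b}(\pi z)_{ab}\,g_{ab}$. We claim that every circuit
$c$ avoiding the label $0$ satisfies
\begin{equation}\label{straighten}
|\alpha(c-\bar c)|\le2^{1-p}\bigl(M(c)/\delta+\cut(c)\bigr).
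\end{equation}
If $\cut(c)=0$ and $M(c)\le\delta$, then $\bar c=0$ and
$|\alpha(c)|\le\delta^{p-1}M(c)$, which suffices. Otherwise we can divide $c$
into at most $2(M(c)/\delta+\cut(c))$ arcs, each of which is a single edge
with differently labeled ends, or has constant label and length at most
$2\delta$. Join each division point $v$ to the center of its label by a path
$g_v$ of length at most $3\delta$, directed toward $v$. An arc $I$ from $v$,
labeled $a$, to $w$, labeled $b$, gives a closed walk $g_v+I-g_w-g_{ab}$ of
length at most $15\delta=\frac12$. These walks sum to $c-\bar c$, and
$|\alpha|\le2^{-p}$ on each. This proves (\ref{straighten}).

Both $M$ and $\cut$ are additive over a circuit decomposition, so
(\ref{straighten}) also holds with $y'$ in place of $c$. Finally, take a
circuit decomposition of $\pi y'=\pi y$ in the complete graph. Its
coefficients sum to at most $|\pi y|$, and each of its circuits gives a closed
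walk in $G$ of length at most $7\delta\nu\le\nu$. Hence
$|\alpha(\overline{y'})|\le\nu^p|\pi y|$. Combining this with (\ref{fewcuts}),
(\ref{dust}) and (\ref{straighten}) proves (3).
\end{proof}

\section{The gap above $2$}\label{gapsection}

The purpose of this section is to prove the following.

\begin{theorem}\label{gap}
For each $N\ge1$ there is $\epsilon(N)\in(0,1)$ with the following property.
Let $t$ and $u$ be commuting self-adjoint operators on $Z(G)$ such that
$uf(t)$ is integral for every $f\in\Z[x]$. If $\|u\|\le N$ and
$\|t\|\le2+\epsilon(N)$, then $u$ annihilates every eigenvector of $t$ whose
eigenvalue lies outside $[-2,2]$.
\end{theorem}

For $\beta,R\ge1$, a \emph{$(\beta,R)$--segment} on $G$ is a family of
commuting self-adjoint operators $D$ and $B_s$, $0\le s\le R$, on $Z(G)$ such
that $\|D\|=1$, each $B_s$ is integral, and
\begin{align}
\|B_s-sD\|&\le\beta &&(0\le s\le R),\label{seg1}\\
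\|B_sB_{s'}-ss'D^2\|&\le\beta &&(0\le s\le1,\ 0\le s'\le R).\label{seg2}
\end{align}
The theorem is an immediate consequence of Propositions \ref{make} and
\ref{nosegment}.

\subsection{Segments from Chebyshev polynomials}

\begin{proposition}\label{make}
Given $N,R\ge1$, there is $\epsilon>0$ such that the following holds. Let $t$
and $u$ be commuting self-adjoint operators with all $uf(t)$ integral,
$\|u\|\le N$ and $\|t\|\le2+\epsilon$. If $u$ is non-zero on an eigenvector of
$t$ with eigenvalue outside $[-2,2]$, then $G$ carries a
$(16N^2,R)$--segment.
\end{proposition}

\begin{proof}
After replacing $t$ by $t^2-2$, we may assume that its spectrum lies in
$[-2,2\cosh\ell]$, where $\ell>0$ is as small as we wish in terms of $N$ and
$R$. Let $Z_+$ be the sum of the eigenspaces with eigenvalue greater than $2$,
and let $Z_0$ be its orthogonal complement. Choose an orthonormal basis $v_i$
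of $Z_+$ with
\[
tv_i=2\cosh(\ell_i)v_i,\qquad uv_i=u_iv_i,\qquad 0<\ell_i\le\ell .
\]
Let $C_k\in\Z[x]$ be defined by $C_k(z+z^{-1})=z^k+z^{-k}$. The integral
operator $uC_k(t)$ has norm at most $2N$ on $Z_0$. Its eigenvalue on $v_i$ is
$f_i(k)$, where $f_i(x)=2u_i\cosh(\ell_ix)$.

Some $u_i$ is non-zero, so $\max_i|f_i'(x)|$ increases continuously from $0$
to $\infty$ on $[0,\infty)$. Let $\rho$ be the point at which it equals
$\sqrt\ell$. Since $\cosh\le1+\sinh$ on $[0,\infty)$, we have
$|f_i''|\le\ell\,(|f_i'|+2N\ell)$ there. On the interval
$[\rho,\rho+R/\sqrt\ell+1]$, Gronwall's inequality gives
\[
|f_i'|+2N\ell\le(\sqrt\ell+2N\ell)\,e^{R\sqrt\ell+\ell}\le2\sqrt\ell
\]
for small $\ell$, and hence also $|f_i''|\le2\ell^{3/2}$.

Put $k(s)=\lceil\rho+s/\sqrt\ell\,\rceil$, and define
\[
B_s=u\bigl(C_{k(s)}(t)-C_{k(0)}(t)\bigr),\qquad
Dv_i=\frac{f_i'(\rho)}{\sqrt\ell}\,v_i,\qquad D|_{Z_0}=0 .
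\]
Then $\|D\|=1$, and $B_s$ has norm at most $4N$ on $Z_0$. On $Z_+$, Taylor's
theorem bounds the norm of $B_s-sD$ by $(R^2+4)\sqrt\ell$, where the term
$4\sqrt\ell$ accounts for rounding. This is at most $1/R$ for small $\ell$. It
follows that, for $s\le1$, the operator $B_sB_{s'}-ss'D^2$ has norm at most
$3$ on $Z_+$ and at most $16N^2$ on $Z_0$.
\end{proof}

\subsection{Segments are short}

\begin{proposition}\label{nosegment}
For each $\beta\ge1$ there is $R\ge1$ such that no metric graph carries a
$(\beta,R)$--segment.
\end{proposition}

\begin{proof}
We first fix some constants, all depending only on $\beta$. Let $L=28\beta^2$,
and take $C$ from Proposition \ref{partition}. Choose $p\ge1$ with
$2^{1-p}C\sqrt L\le\frac14$. Let $b_i=4L\log_2(4i)/i$, choose $n\ge1$ so that
\[
16C\beta^4\sum_{i>n}b_i^2\le\tfrac1{16},
\qquad\text{and put}\qquad W=64C\beta^2\sum_{i\le n}b_i .
\]
Let $F\ge(2W+1)^{Cn}$ be an integer, let $Q=2F+2$, and take
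$R>64\,C^{p+1}\beta^2Q^3$. In particular $R\ge2\beta$. Suppose that $G$
carries a $(\beta,R)$--segment.

\smallskip\emph{An extremal circuit.}
Let $v$ be a common eigenvector of the operators with $Dv=\pm v$, and set
$\alpha=\langle v,\cdot\rangle$. Choose a circuit $\gamma$ that maximizes
$|\alpha(\gamma)|/M(\gamma)^p$. Multiplying all lengths by a constant does not
affect the segment, so we may assume $M(\gamma)=1$. We then scale $\alpha$ so
that $\alpha(\gamma)=1$. Now $\|\gamma\|=1$ and $\alpha$ is $p$--small. Set
\[
x=B_R\gamma,\qquad y=B_1x .
\]
Lemma \ref{sizelemma} applies to $z_s=B_s\gamma$ by (\ref{seg1}), and to
$z_s=B_1B_s\gamma$ by (\ref{seg2}). So $x$ and $y$ have size at most $L$.

By (\ref{seg2}), $\|y\|\le2R$, and then $M(y)\le2R\sqrt L$ by (\ref{mass}).
Also $\alpha(y)$ is the eigenvalue of $B_1B_R$ on $v$, so
$\alpha(y)\ge R-\beta\ge R/2$. Let $\pi$ be the random map that Proposition
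\ref{partition} assigns to $y$. By the choice of $p$, with probability at
least $\frac34$ we have
\begin{equation}\label{large}
|\pi y|\ge R/(4C^p).
\end{equation}

\smallskip\emph{Many values.}
For $1\le j\le Q$, let $y_j=B_{j/Q}\,x$ and $w_j=Qy_j-jy$. The cycle $w_j$ is
integral, and $\|w_j\|\le2\beta Q$ by (\ref{seg2}). Thus
$M(w_j)\le4\beta^2Q^2$. By Proposition \ref{partition}(1) and Markov's
inequality, with probability at least $\frac34$ we have
\begin{equation}\label{errors}
\sum_j|\pi w_j|\le16C\beta^2Q^3 .
\end{equation}
If (\ref{large}) and (\ref{errors}) both hold, then the $Q$ vectors $\pi y_j$
are distinct. Indeed, $\pi y_j=\pi y_{j'}$ with $j\neq j'$ would give
$(j'-j)\pi y=\pi w_j-\pi w_{j'}$, contrary to the choice of $R$.

\smallskip\emph{Few values.}
By Lemma \ref{short}, $x=\sum\xi_ic_i$ with $M(c_i)\le b_i$. Let
$z_{ij}=B_{j/Q}\,c_i$, so that $y_j=\sum_i\xi_iz_{ij}$. Each $z_{ij}$ is
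integral, and $\|B_{j/Q}\|\le2\beta$ by (\ref{seg1}). Therefore
\[
M(z_{ij})\le\|z_{ij}\|^2\le4\beta^2b_i .
\]
Call $j$ \emph{good} if $\pi z_{ij}=0$ for all $i>n$ and
$\sum_{i\le n}|\pi z_{ij}|\le W$. By parts (2) and (1) of Proposition
\ref{partition}, each of these conditions fails with probability at most
$\frac1{16}$. So with probability at least $\frac34$ there are at least
$Q/2=F+1$ good indices.

For good $j$ we have $\pi y_j=\sum_{i\le n}\xi_i\,\pi z_{ij}$. The
coefficients $\xi_i$ do not depend on $j$, and the $\pi z_{ij}$ are integer
vectors with at most $C$ entries, each of modulus at most $W$. Hence $\pi y_j$
takes at most $F$ values as $j$ ranges over the good indices.

Three events of probability at least $\frac34$ have a common point. At such a
point the $\pi y_j$ are distinct, and yet two of them coincide. This is a
contradiction.
\end{proof}

\section{Dilatation bounds}\label{bounds}

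We return to the notation of Section \ref{surfaces}. Define $\lambda_k>1$ by
$\lambda_k+\lambda_k^{-1}=2+\epsilon(2\cdot6^k)$.

\begin{theorem}\label{main1}
If $\Stab(q)$ contains a non-trivial positive multi-twist and
$d(q)\ge r(q)-k$, then $\lambda(\phi)\ge\lambda_k$ for every pseudo-Anosov
$\phi\in\Stab(q)$.
\end{theorem}

\begin{theorem}\label{main2}
If $\Stab(q)$ contains a non-trivial positive multi-twist, then every
pseudo-Anosov $\phi\in\Stab(q)$ satisfies
$\lambda(\phi)+\lambda(\phi)^{-1}>2+\epsilon(e(q))$.
\end{theorem}

\begin{theorem}\label{main3}
If the characteristic polynomial of $\mathcal N\mathcal N^t$ is irreducible,
then $\lambda(\phi)\ge\lambda_0$ for every pseudo-Anosov
$\phi\in\Stab(q_{A,B})$.
\end{theorem}

In each case we lift $\phi$ to $X$, which does not change its dilatation, and
apply the following criterion.

\begin{proposition}\label{criterion}
Let $T$ be an affine multi-twist of $X$ as in (\ref{twist}). Let $t$ and $u$
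be self-adjoint operators on $H$ that commute with each other and with $T_*$,
and suppose $uf(t)$ is integral for all $f\in\Z[x]$. Suppose further that
\begin{enumerate}
\item on $V$, the operator $t$ equals $\theta$ and $u$ is a non-zero scalar;
\item the eigenvalues of $t$ have modulus at most $|\theta|$, and those of $u$
have modulus at most $N$.
\end{enumerate}
Then $|\theta|>2+\epsilon(N)$.
\end{proposition}

\begin{proof}
By Lemma \ref{descend}, $t_G$ and $u_G$ are commuting self-adjoint operators,
all $u_Gf(t_G)$ are integral, $\|t_G\|\le|\theta|$ and $\|u_G\|\le N$. A
non-zero vector in $\kappa(V)$ is an eigenvector of $t_G$ with eigenvalue
$\theta\notin[-2,2]$, and $u_G$ does not annihilate it. Now apply Theorem
\ref{gap}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Take $t=\tau\Pi$ and $u=e(q)\Pi$. Then $uf(t)=f(\tau)u$ is integral.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
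We may assume $|\theta|\le3$. Let $U'=U^\perp\cap H^-$. This is a rational
symplectic subspace of dimension $2j$, where $j=r(q)-d(q)\le k$. The
characteristic polynomial of $\phi_*$ on $U'$ is reciprocal, so it equals
$z^jh(z+z^{-1})$ for a monic $h\in\Z[x]$ of degree $j$. By the
Cayley--Hamilton theorem, $h(\tau)=0$ on $U'$. The roots of $h$ have modulus
at most $3$, and $h(\theta)\ne0$ by Theorem \ref{simple}. Take
\[
t=\tau\Pi,\qquad u=(1-\iota)h(\tau)=2h(\tau)\Pi .
\]
The first expression for $u$ shows that $uf(t)=f(\tau)u$ is integral. The
second shows that $u$ commutes with $T_*$, and that its eigenvalues have
modulus at most $2\cdot6^k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Let $\mu^2$ be the leading eigenvalue of $\mathcal N\mathcal N^t$. The
derivative of $T_AT_B^{-1}$ has trace $\pm(2+\mu^2)$ (see
\cite[Section 5]{Le}), so $d(q_{A,B})=n$. The curves $a_i$ are the cores of
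the cylinders in which $T_A$ twists. Let $T$ be the lift of $T_A$ that twists
once in each component of the preimages of these cylinders.

If $X\ne S$, each $a_i$ has two lifts, and a class in $H^-$ has the same
intersection number with both, up to sign. So in all cases
$\dim\kappa(H^-)\le n$. On the other hand $\kappa(U)$ is a rational subspace
containing a $\theta$--eigenvector of the rational operator $(\tau\Pi)_G$, so
its dimension is at least $n$. By (\ref{pairing}), $\kappa(U)$ is orthogonal
to $\kappa(U')$, where $U'=U^\perp\cap H^-$. Hence $\kappa(U')=0$, which means
that $T_*$ is the identity on $U'$.

It follows that $\tau$ commutes with $T_*$ on all of $H^-$. Apply Proposition
\ref{criterion} with $u=1-\iota$, $t=\tau u/2$ and $N=2$.
\end{proof}

\section{Applications and questions}\label{applications}

\subsection{Short geodesics on Teichm\"uller curves}

The case $k=0$ of Theorem \ref{main1} gives the following.

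\begin{corollary}\label{primitive}
Every closed geodesic on an algebraically primitive Teichm\"uller curve, in
any genus and any stratum, has length at least $\log\lambda_0$.
\end{corollary}

The Mahler measure of $\lambda$ is at least $\lambda$, so Lehmer's question
has a positive answer for the dilatations on these curves. The same case of
the theorem also gives an obstruction to parabolics. Unlike that of Hubert and
Lanneau \cite{HL}, it does not depend on the trace field having a complex
place.

\begin{corollary}
Let $\phi$ be a pseudo-Anosov with orientable foliations whose characteristic
polynomial on $H_1(S;\Q)$ is irreducible. If $\lambda(\phi)<\lambda_0$, then
the Veech group containing $\phi$ has no parabolic element.
\end{corollary}

Suppose there were Teichm\"uller curves, generated by differentials $q_i$,
carrying closed geodesics with lengths tending to $0$. Then $r(q_i)-d(q_i)$
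and $e(q_i)$ would tend to infinity, by Theorems \ref{main1} and \ref{main2}.
So would $d(q_i)$, because only finitely many algebraic integers of bounded
degree have all their conjugates of modulus at most $3$. This is the case of
Leininger's question that remains open.

\subsection{The limits of the gap}

The constant $\epsilon(N)$ in Theorem \ref{gap} must tend to $0$ with $1/N$.
Indeed, for $\epsilon>0$ the interval $[-2+\epsilon/2,\,2+\epsilon]$ contains
infinitely many complete sets of conjugate algebraic integers (Robinson
\cite{Ro}). By Kronecker's theorem only finitely many of them lie in $[-2,2]$.
Each of the others occurs in the spectrum of an integer symmetric matrix
(Estes \cite{Es}). We may take $G$ to be a bouquet, $t$ the restriction of the
matrix to the corresponding eigenspaces, extended by zero, and $u$ an integral
multiple of the projection onto them. So the remaining case cannot be settled
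by improving the constants in Theorem \ref{gap}.

\begin{question}
Can one take $2+\epsilon(1)$ to be any number less than
$\lambda_L^{1/2}+\lambda_L^{-1/2}$, as one can for a bouquet of unit circles?
Does Theorem \ref{main1} hold for $k=0$ with the constant $\lambda_L$?
\end{question}

\begin{question}
Is there a similar gap above $2$ for the Rosati-symmetric endomorphisms of
Jacobians of smooth complex curves?
\end{question}

\section{Appendix: An explicit constant}

If $\phi$ fixes the zeros of $\omega$, the operator $\tau_G$ extends to all
chains of $G$, and we can appeal to \cite{MS} in place of Theorem \ref{gap}.

\begin{theorem}\label{explicit}
Suppose $q=\omega^2$, $d(q)=g\ge2$, and $\Stab(q)$ contains a non-trivial
positive multi-twist. If a pseudo-Anosov $\phi\in\Stab(q)$ fixes each zero of
$\omega$, then $\lambda(\phi)\ge\sqrt{\lambda_L}\approx1.0845$.
\end{theorem}

The hypothesis on $\phi$ is automatic when $\omega$ has a single zero.
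Leininger's example with dilatation $\lambda_L$ has a single zero and
$d(q)=g=5$, so the best constant lies between $\sqrt{\lambda_L}$ and
$\lambda_L$.

\begin{proof}
Let $\Sigma$ be the set of zeros. Take $T$ as in (\ref{twist}), using the
maximal cylinders, so that $T$ fixes $\Sigma$ pointwise. Each cylinder is
crossed by a saddle connection. Hence $\kappa$ extends to a surjection from
$H_1(X,\Sigma;\Z)$ onto the integral $1$--chains of $G$.

Here $U=H$, so $\phi_*-1$ is invertible on $H$. It maps relative classes to
absolute ones, and so its kernel $Y\subset H_1(X,\Sigma;\Q)$ is a complement
to $H_1(X;\Q)$. The period map $\hol(x)=\int_x\omega$ vanishes on $Y$, because
$D\phi$ fixes no non-zero vector. It is injective on $H_1(X;\Q)$, because a
rational class orthogonal to $V$ is orthogonal to $U$. Thus $Y=\ker(\hol)$,
and $Y$ is invariant under $T_*$. Then
$(T_*-1)Y\subset Y\cap H_1(X;\Q)=0$, and (\ref{pairing}), with $x\in Y$, shows
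that $\kappa(Y)$ is orthogonal to $Z(G)$.

Let $t$ be the operator on chains that equals $\tau_G$ on $Z(G)$ and $2$ on
$Z(G)^\perp$. It is self-adjoint, of norm $|\theta|$. It satisfies
$t\kappa=\kappa\tau$ on both $H$ and $Y$, so it is integral. The matrix
$A_{ef}=\sqrt{m_e/m_f}\;t_{ef}$ is symmetric and similar to $t$, and
$A_{ef}^2=t_{ef}t_{fe}\in\Z$. So the entries of $A$ lie in a ring
$\Z[\sqrt{p_1},\dots,\sqrt{p_n}]$, with the $p_i$ distinct primes.

By the four squares theorem there is an integer $4\times4$ matrix $J_i$ with
$J_iJ_i^t=p_iI$. Then
$\left(\begin{smallmatrix}0&J_i\\J_i^t&0\end{smallmatrix}\right)$ is a
symmetric square root of $p_iI$, and tensor products make these square roots
commute. Substituting them into $A$ gives an integer symmetric matrix similar
to a direct sum of Galois conjugates of $A$. Each conjugate has the same
characteristic polynomial as $t$, so the new matrix has spectral radius
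$|\theta|>2$. McKee and Smyth \cite[Section 1]{MS} show that an integer
symmetric matrix with spectral radius greater than $2$ has spectral radius at
least $\lambda_L^{1/2}+\lambda_L^{-1/2}$. The theorem follows.
\end{proof}

\end{document}
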